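\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hyphens]{url}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{acor}{Corollary}[athm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
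\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\Bor}{\mathrm{Bor}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ot}{\leftarrow}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Graph cobordisms and the stable cohomology of homotopy automorphisms}
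\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a simply connected oriented Poincar\'e complex of dimension $2n\ge4$. We compute the rational cohomology of $\mathbf{B}\mathrm{hAut}^+(M)$ in a range of degrees that tends to infinity with the genus of $M$. We first treat the moduli space of such complexes with an $n$-connected map to a space $B$. Its stable cohomology is freely generated by Borel classes and by the characteristic classes that the graph field theory associates with graphs mapping to $B$.

This is a rational counterpart, for homotopy automorphisms, of the theorem of Galatius and Randal-Williams on diffeomorphisms. It carries the Berglund--Madsen calculation from connected sums of $S^n\times S^n$ over to all simply connected closed manifolds of even dimension. It also shows that graph cobordisms, together with Borel classes, account for all stable operations on the cochains of the fibres of a Poincar\'e fibration.
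\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Characteristic classes of Poincar\'e fibrations}
We fix an even number $d=2n\ge4$, and we take all (co)homology with rational coefficients. We let $M$ be a simply connected finite Poincar\'e complex of dimension $d$ with a chosen fundamental class, for instance a closed oriented manifold. The ring of characteristic classes of oriented fibrations with fibre $M$ is $H^*(\bB\hAut^+(M))$.

For smooth bundles with fibre a manifold of dimension $d\ge6$, the analogous ring is known in a range that grows with the number of summands $S^n\times S^n$. Galatius and Randal-Williams \cite{GRW1,GRW2} express it through an infinite loop space that only depends on the tangential $(n-1)$-type. For homotopy automorphisms, the calculations known to us concern connected sums of copies of one product of spheres, relative to a disc. They are due to Berglund--Madsen \cite{BM} for $S^n\times S^n$, and to Stoll \cite{Stoll} for certain $S^k\times S^l$. In both cases the answer involves the homology of the groups $\Out(F_r)$.

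The graph field theory of Bianchi \cite{Bianchi} produces, for every $M$, maps
\begin{equation}\label{eq:Out}
H_k(\Out(F_r))\to H^{d(r-1)-k}(\bB\hAut^+(M)),\qquad r\ge2.
\end{equation}
As explained in \cite[\S1.3]{Bianchi}, classes of this kind were first announced by Berglund, and the same maps were constructed by Barkan--Steinebrunner. One would like to know whether these classes are independent, and which classes are missing for a general $M$. We answer both questions in a stable range.

\subsection{Graph classes}
Let $B$ be a simply connected space with finitely generated homotopy groups.

\begin{defn}\label{defn:admissible}
A map $\ell\colon M\to B$ is \emph{admissible} if $\ell^*\colon H^i(B)\to H^i(M)$ is bijective for $i<n$ and injective for $i=n$. Every $n$-connected map is admissible. We let $\fM(M,\ell)$ be the component of $(M,\ell)$ in the moduli space of oriented Poincar\'e complexes with a map to $B$.

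Let $K$ be the quotient of $\ker(H_n(M)\to H_n(B))$ by the radical of the intersection form. The \emph{genus} of $(M,\ell)$ is the Witt index of $K$, i.e.\ the largest dimension of an isotropic subspace.
\end{defn}

Connected sum with $S^n\times S^n$ raises the genus by one. The group $\pi_1\fM(M,\ell)$ acts on $K$, and its image turns out to be arithmetic. This gives the \emph{Borel classes}, which we collect in a polynomial ring
\[
\Bor_n=\Q[y_1,y_2,\dots],\qquad |y_i|=4i-2\text{ for $n$ odd},\quad |y_i|=4i\text{ for $n$ even}.
\]

By a \emph{graph} we mean a space equivalent to a finite complex of dimension $\le1$. We grade complexes cohomologically, so that $\Q[-j]$ lies in degree $j$.

\begin{defn}\label{defn:W}
For a finite set $S$ we define complexes
\[
\cW(B)=\colim_{G}\,C^*(B^G)[d\chi(G)],\qquad \cW_S(B)=\colim_{S\to G}\,C^*(B^G)[d\chi(G)].
\]
The first colimit is over the moduli space of connected graphs. The second is over the moduli space of graphs with a map from $S$ that hits every component.
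\end{defn}

Sorting connected graphs by their rank, we get
\[
\cW(B)\simeq C^*(B)[d]\ \oplus\ C^*(LB)_{hO(2)}\ \oplus\ \bigoplus_{r\ge2}C^*\big(B^{\vee_rS^1}\big)_{h\Out(F_r)}[-d(r-1)].
\]
In Section \ref{sec:classes} we use the graph field theory to define a map
\[
\kappa\colon\cW(B)\to C^*(\fM(M,\ell)).
\]
On the first summand it is fibre integration, and for $B=*$ it induces \eqref{eq:Out}. We also define maps $\kappa_S\colon\cW_S(B)[-d|S|]\to C^*(\fM(M,\ell)^S)$, where $\fM(M,\ell)^S$ denotes the $S$-fold fibre power of the universal fibration.

\subsection{Stable cohomology}
Our main result is the following.

\begin{athm}\label{thm:A}
For every $N$ there is a number $g_N$, independent of $n$, $M$ and $B$, with the following property. Let $\ell\colon M\to B$ be admissible of genus at least $g_N$, and write $\fM=\fM(M,\ell)$.
\begin{enumerate}
\item The Borel classes and $\kappa$ give a ring isomorphism in degrees $\le N$
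\[
\Bor_n\otimes\Sym\big(H^{>0}(\cW(B))\big)\xrightarrow{\ \cong\ }H^*(\fM).
\]
\item For every finite set $S$, the map $\kappa_S$ gives an isomorphism in degrees $\le N$
\[
H^*(\fM)\otimes H^*\big(\cW_S(B)[-d|S|]\big)\xrightarrow{\ \cong\ }H^*(\fM^S).
\]
\end{enumerate}
\end{athm}

By Poincar\'e duality, $H^*(\fM^{S\sqcup T})$ is a shift of the group of all operations
\[
C^*(M)^{\otimes S}\to C^*(M)^{\otimes T}
\]
that are defined over $\fM$. Thus part (2) is a converse to the construction of the graph field theory between finite sets. In the stable range, the homology of graph cobordisms without closed components provides a basis of all operations, as a module over the characteristic classes.

\begin{acor}\label{cor:A1}
Assume that $H^i(M)=0$ for $0<i<n$, and that the intersection form has Witt index at least $g_N$. Then in degrees $\le N$ the ring $H^*(\bB\hAut^+(M))$ is freely generated by the Borel classes and by the images under \eqref{eq:Out} of a basis of $\bigoplus_{r\ge2}H_*(\Out(F_r))$. This applies to every simply connected closed $4$-manifold with $\min(b^+,b^-)\ge g_N$.
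\end{acor}

To treat $\bB\hAut^+(M)$ for a general $M$, we take for $B$ the Postnikov truncation $\tau_{\le n-1}M$. The adjoint of $\kappa$ maps $\fM(M,\ell)$ to a component $X$ of the infinite loop space $\Omega^\infty\cW(B)^\vee$. Let $\cA\subseteq\hAut(B)$ be the union of the components hit by $\hAut^+(M)$.

\begin{athm}\label{thm:B}
If $M\to\tau_{\le n-1}M$ has genus at least $g_{N+1}$, then a natural map $\bB\hAut^+(M)\to X\hq\cA$ and the Borel classes give an isomorphism in degrees $\le N$
\[
\Bor_n\otimes H^*(X\hq\cA)\xrightarrow{\ \cong\ }H^*(\bB\hAut^+(M)).
\]
\end{athm}

The hypothesis holds for $M\#(S^n\times S^n)^{\#g}$, for every $M$, as soon as $g\ge g_{N+1}$. We work out one family of examples.

\begin{acor}\label{cor:B1}
Let $M$ be a smooth projective complete intersection of odd complex dimension $n\ge3$, with $b_n(M)\ge2g_N$. In degrees $\le N$ the ring $H^*(\bB\hAut^+(M))$ is freely generated by:
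\begin{itemize}
\item the Borel classes, in degrees $2,6,10,\dots$;
\item one class in each degree $4,6,8,\dots$, from the point;
\item one class in each degree $2,4,6,\dots$, from the circle;
\item for $r\ge2$ and $i,j,k\ge0$, a basis of $H_k(\Out(F_r);\Lambda^iH_1(F_r))$, placed in degree $2n(r-1)+2j+i-k$.
\end{itemize}
\end{acor}

\begin{rem}
We make no claim about integral coefficients, odd dimensions or non-trivial fundamental groups. One may take $g_N=\max(b_N,\lceil3(N+1)/2\rceil)$, where $b_N$ is the bound in Borel's Theorem \ref{thm:Borel}.
\end{rem}

The proof uses neither a dg Lie model of $M$ nor a graph complex. We consider the universal tensor category containing a Frobenius algebra under $C^*(B)$. The endomorphisms of its unit are given by graphs (Section \ref{sec:classes}). The main step describes the same category as modules over an algebra $\cO$ in the universal category containing a symmetric form, where $\cO$ only has generators of positive degree (Sections \ref{sec:linear} and \ref{sec:tower}). Evaluating $\cO$ at $K$ then gives a Sullivan model for the homotopy fibre of the map from $\fM$ to the classifying space of an arithmetic group (Section \ref{sec:comparison}).

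\subsection{Related work}
\begin{description}[style=unboxed,leftmargin=0cm]
\item[Stable calculations] The combination of Borel's theorem with invariant theory is taken from \cite{BM}, which builds on Kontsevich \cite{Kontsevich}. For $M=(S^n\times S^n)^{\#g}$, Corollary \ref{cor:A1} gives the same abstract ring that \cite{BM} find relative to a disc. Fu--Wu \cite{FuWu} extend the block diffeomorphism calculation of \cite{BM} to punctured connected sums of $S^2\times S^2$. Section \ref{sec:comparison} is in the spirit of the algebraic models of Berglund--Zeman \cite{BZeman}. Kupers--Randal-Williams \cite{KRW} use Brauer categories to study Torelli groups.
\item[Graph classes] Other constructions of classes of fibrations from graph complexes appear in \cite{Matsuyuki}, and in loop order one in \cite{NaefStoll}. According to \cite[\S1.3]{Bianchi}, the classes \eqref{eq:Out} are known to agree with Berglund's only in even degrees; we do not use such a comparison. The integration maps of Section \ref{sec:classes} are instances of the action of graph cobordisms on factorisation homology, due to Bianchi--Zhang \cite{BZhang}.
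\item[Deformations] Viewing an algebra as a filtered deformation of a simpler one goes back to Halperin--Stasheff \cite{HS}. Section \ref{sec:tower} uses this idea in the form of Goerss--Hopkins theory, compare \cite{PV}.
\end{description}

\section{Preliminaries}
In this section we fix our language and state the results that we quote.

\subsection{Moduli problems}\label{subsec:moduli}
A \emph{tensor category} is a presentably symmetric monoidal, stable, $\Q$-linear $\infty$-category, and tensor functors preserve colimits. All algebras are commutative, and $\Sym$ is the free algebra functor. We write $\Hom(X,Y)\in\Mod_\Q$ for morphism complexes, $\langle X\rangle$ for $\Hom(\one,X)$, and $Y/X$ for the cofibre of a given map $X\to Y$. A complex $Y\in\Mod_\Q$ also denotes the object $Y\otimes\one$ of any tensor category.

A \emph{moduli problem} is a functor $\fX$ from tensor categories to spaces that is corepresented by a tensor category $\cU(\fX)$. We identify a point $\xi\in\fX(\cC)$ with a tensor functor $\cU(\fX)\to\cC$. If $\cO$ is an algebra in $\cU(\fX)$, then $\Mod_\cO(\cU(\fX))$ corepresents pairs of a point $\xi$ and an algebra map $\xi(\cO)\to\one$ \cite[\S4.8.5]{HA}.

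\begin{defn}\label{defn:elementary}
Let $o\colon W[-1]\to\one$ be a morphism in $\cU(\fX)$. Let $\fX'(\cC)$ be the space of points $\xi\in\fX(\cC)$ with a nullhomotopy of $\xi(o)$. We call $\fX'\to\fX$ an \emph{elementary extension by $W$}.
\end{defn}

The problem $\fX'$ is corepresented by modules over $\one\otimes_{\Sym(W[-1])}\one$, where the two structure maps are induced by $o$ and by $0$. This algebra has an exhaustive filtration with graded pieces $\Sym^kW$, $k\ge0$. Its cotangent complex at any augmentation is the image of $W$. When $o=0$, the additional datum is just a map $\xi(W)\to\one$.

\subsection{Frobenius algebras and forms}
A \emph{form} on $V\in\cC$ is a map $\Sym^2V\to\one[-d]$. It is \emph{nondegenerate} if $V$ is dualisable and the form identifies $V$ with $V^\vee[-d]$. An \emph{isometric} map comes with a homotopy between the two forms on its source. It is \emph{isotropic} if the source carries the zero form. A \emph{Frobenius algebra} is an algebra $A$ with a trace $\lambda\colon A\to\one[-d]$ such that the trace of the product is nondegenerate.

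Let $\Gr$ be the symmetric monoidal $\infty$-category of finite sets and cospans $S\to G\ot T$ in which $G$ is a graph. Let $\Bord$ be the unoriented $1$-dimensional bordism category. We use two universal properties, both stated for the unshifted case $d=0$.
\begin{itemize}
\item Symmetric monoidal functors out of $\Gr$ are Frobenius algebras. This theorem is due to Barkan--Steinebrunner; see \cite{BianchiGr} for a proof and \cite[\S2]{BZhang} for the statement.
\item Symmetric monoidal functors out of $\Bord$ are objects with a nondegenerate form. This is the cobordism hypothesis in dimension one \cite[Theorem 2.4.26]{LurieTFT}; see also \cite{Harpaz}.
\end{itemize}

\begin{lem}\label{lem:universal}
Frobenius algebras and objects with a nondegenerate form are moduli problems. In both universal categories the unit is compact, and the universal object $A$ satisfies
\[
\Hom(A^{\otimes S},\one)\simeq\colim_{G\in\cD(S,\emptyset)}\Q[d\chi(G)],
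\]
where $\cD=\Gr$ or $\cD=\Bord$ respectively. This is compatible with composition and with disjoint union.
\end{lem}
\begin{proof}
This is a simple case of the twisting in \cite[\S5]{Bianchi}. As $d$ is even, $j\mapsto\Q[dj]$ defines a symmetric monoidal functor from the discrete group $\Z$ to any tensor category $\cC$. The quotient $\cC/\Z$ has morphism spaces $\coprod_j\cC(X,Y[-dj])$, and it maps to $\bB\Z$ with fibre $\cC$.

A Frobenius algebra in $\cC$ is an unshifted Frobenius algebra in $\cC/\Z$ whose trace lies over $1\in\Z$, and similarly for forms. It is therefore a symmetric monoidal functor $\cD\to\cC/\Z$ over $\bB\Z$, where $\cD\to\bB\Z$ is the relative Euler characteristic $\chi(G,T)$. Passing to fibres, this is the same as a symmetric monoidal functor under $\Z$ from $\tilde\cD=\cD\times_{\bB\Z}*$ to $\cC$. Hence the universal category is
\[
\Fun(\tilde\cD^{\mathrm{op}},\Mod_\Q)\otimes_{\Fun(\Z,\Mod_\Q)}\Mod_\Q,
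\]
which has compact unit and the stated morphism complexes.
\end{proof}

\begin{nota}\label{nota:B}
Let $\fB$ be the moduli problem of objects $U$ with a nondegenerate form. We put $\cB=\cU(\fB)$, $\sK=U[n]\in\cB$ and $\cE=\Hom_\cB(\one,\one)$.
\end{nota}

The object $\sK$ is self-dual. Closed $1$-manifolds have Euler characteristic zero, so $\cE$ lies in degrees $\le0$. The $\cE$-module $\langle\sK^{\otimes k}\rangle$ is free on the perfect matchings of $k$ points, placed in degree $0$.

\subsection{Rational homotopy theory and arithmetic groups}
An algebra $Z$ in $\Mod_\Q$ is \emph{connected} if $Z/\Q$ lies in degrees $\ge1$. We use the following standard facts.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} A connected algebra $Z$ has a minimal Sullivan model. Its generators lie in degrees $\ge1$ and compute the cotangent complex $\LL_Z\otimes_Z\Q$. A map of connected algebras that is an equivalence on these complexes is an equivalence. If there are finitely many generators in each degree, then $\map(Z,\Q)$ is a connected nilpotent rational space with cochain algebra $Z$. The cochain functor is fully faithful on simply connected rational spaces of finite type \cite{Sullivan,BG}.
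\item\label{R2} For $B$ as above, $\map(M,B)\to\map(M_\Q,B_\Q)$ is finite-to-one on $\pi_0$. On each component it is the rationalisation of a nilpotent space of finite type \cite[Chapter II]{HMR}.
\item\label{R3} The group $\pi_0\hAut(M_\Q)$ is the group of rational points of a linear algebraic group $\bH$, a quotient of the automorphism group of the (truncated) minimal model. The action of $\bH$ on $H^*(M)$ has unipotent kernel. The map $\pi_0\hAut(M)\to\bH(\Q)$ has finite kernel and arithmetic image \cite{Sullivan,Wilkerson}.
\end{enumerate}

Let $K$ be a rational vector space with a nondegenerate $(-1)^n$-symmetric form, and let $\bG$ be its orthogonal or symplectic group. By classical invariant theory, perfect matchings span $(K^{\otimes k})^\bG$, and they are linearly independent for $k\le\dim K$.

\begin{thm}[Borel \cite{Borel1,Borel2}]\label{thm:Borel}
For every $N$ there is a number $b_N$ such that the following hold in degrees $\le N$, whenever $K$ has Witt index at least $b_N$ and $\Gamma\subset\bG(\Q)$ is arithmetic.
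\begin{enumerate}
\item $H^*(\Gamma)\cong\Bor_n$, compatibly with restriction to arithmetic subgroups.
\item $H^*(\Gamma;E)=0$ for every non-trivial irreducible constituent $E$ of $K^{\otimes k}$ with $k\le3N$.
\end{enumerate}
\end{thm}

\section{Frobenius algebras under a fixed algebra}\label{sec:classes}
In this section we define the graph classes, and we compute them in the universal example.

\subsection{Integration over a graph}\label{subsec:integration}
Let $A$ be a Frobenius algebra in $\cC$, and let $f\colon C\to A$ be a map of algebras. For a space $G$, the tensor $G\otimes C$ in algebras has underlying object $\colim_{(T\to G)\in\Fin_{/G}}C^{\otimes T}$. Let $G$ be a graph with maps from finite sets $S$ and $T$. The morphism $S\sqcup T\to G\ot\emptyset$ of $\Gr$ gives a map
\[
A^{\otimes S}\otimes C^{\otimes T}\xrightarrow{f}A^{\otimes(S\sqcup T)}\to\one[-d\chi(G)].
\]
As $T\to G$ varies, these morphisms of $\Gr$ form a cone on $\Fin_{/G}$, naturally in $S\to G$. Define $\cW(C)$ and $\cW_S(C)$ as in Definition \ref{defn:W}, with $G\otimes C$ in place of $C^*(B^G)$. Passing to colimits, we obtain maps
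\begin{equation}\label{eq:integration}
\cW(C)\to\one,\qquad A^{\otimes S}\otimes\cW_S(C)\to\one.
\end{equation}

For $C=C^*(B)$ we have $G\otimes C\simeq C^*(B^G)$ by the Eilenberg--Moore theorem. The cochains of the fibres of the universal fibration form a Frobenius algebra under $C$ in $\Fun(\fM(M,\ell),\Mod_\Q)$. The trace needs no coherence data, since $\map(C^*(M),\Q[-d])$ is discrete. Using $A^\vee\simeq A[d]$, the maps \eqref{eq:integration} give the maps $\kappa$ and $\kappa_S$ of the introduction. For $B=*$, the map $\kappa$ simply evaluates the field theory of $A$ on closed graphs.

\begin{prop}\label{prop:graphs}
Let $C$ be an algebra in $\Mod_\Q$. Frobenius algebras under $C$ form a moduli problem. In its universal category, the maps \eqref{eq:integration} induce equivalences
\[
\cW_S(C)\otimes\Sym(\cW(C))\xrightarrow{\ \simeq\ }\Hom(A^{\otimes S},\one).
\]
\end{prop}
\begin{proof}
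Let $\cU_0$ be the universal category for Frobenius algebras. Since $A$ is dualisable, the functor $A\otimes-$ on algebras in $\cU_0$ has a left adjoint $\cR$. It satisfies $\cR(\Sym Y)=\Sym(Y\otimes A^\vee)$, and its formation commutes with tensor functors. Thus our problem is corepresented by $\Mod_{\cR(C)}(\cU_0)$, and the target of our map is $\Hom_{\cU_0}(A^{\otimes S},\cR(C))$.

Source and target preserve sifted colimits in $C$, so we may assume $C=\Sym Y$. By Lemma \ref{lem:universal} the target is then
\[
\bigoplus_{t\ge0}\Big(Y^{\otimes t}\otimes\colim_{S\sqcup\{1,\dots,t\}\to G}\Q[d\chi(G)]\Big)_{h\Sigma_t},
\]
where $G$ ranges over all graphs. We also have $G\otimes C=\bigoplus_t(Y^{\otimes t}\otimes C_*(G^t))_{h\Sigma_t}$. So the target is $\colim_{S\to G}(G\otimes C)[d\chi(G)]$, and by construction the identification is given by integration. Finally, a graph under $S$ is uniquely the disjoint union of the components that meet $S$ and of a finite collection of further connected graphs. Disjoint union corresponds to the product, and the claim follows.
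\end{proof}

\subsection{The moduli problem $\fF$}
\begin{nota}\label{nota:C}
From now on we fix an admissible $\ell\colon M\to B$, and we write $C=C^*(B)$, $\cW=\cW(B)$ and $\cW_S=\cW_S(B)$. We choose an equivalence of complexes $C\simeq\bigoplus_iH^i(B)[-i]$, with the unit as the summand $i=0$. Symbols such as $C^{\le d}$ denote partial sums. Let $x_0\colon C^{\le d}\to\Q[-d]$ be evaluation on $\ell_*[M]$; it is zero on $C^{<d}$.
\end{nota}

\begin{defn}\label{defn:F}
Let $\fF(\cC)$ be the space of Frobenius algebras $(A,\lambda)$ in $\cC$ with an algebra map $f\colon C\to A$ and a homotopy from $\lambda f|_{C^{\le d}}$ to $x_0$.
\end{defn}

This problem is obtained from that of Proposition \ref{prop:graphs} by base change along the map $\Sym(C^{\le d}[d])\to\Q$ given by $x_0$. Hence
\begin{equation}\label{eq:HomF}
\Hom_{\cU(\fF)}(A^{\otimes S},\one)\simeq\cW_S\otimes\Sym(\cW)\otimes_{\Sym(C^{\le d}[d])}\Q.
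\end{equation}

\section{The linear data}\label{sec:linear}
In this section and the next we construct a map $\fF\to\fB$ and factor it into elementary extensions.

\subsection{Positive objects}
\begin{defn}\label{defn:type}
Let $\fX$ be a moduli problem over $\fB$, and let $\Theta\subseteq\N\times\Z$. Consider the smallest full subcategory of $\cU(\fX)$ that contains $0$ and the objects $\sK^{\otimes k}[-j]$ for $(k,j)\in\Theta$, and that is closed under extensions, retracts and filtered colimits. Its objects are said to have \emph{type} $\Theta$.

An object is \emph{non-negative} if it has type $\{k\le3j\}$. It is \emph{positive} if it has type $\{k\le3j,\ j\ge1\}$. It is \emph{scalar of degree $\ge s$} if it has type $\{k=0,\ j\ge s\}$.
\end{defn}

Types are preserved by tensor functors under $\cB$, and they add under tensor products. Moreover $\Sym^kW$ is a retract of $W^{\otimes k}$.

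\begin{lem}\label{lem:positive}
Let $\fX\to\fB$ be the limit of a tower of elementary extensions by positive objects. Then $\cU(\fX)\simeq\Mod_\cO(\cB)$ for an algebra $\cO$ such that $\cO/\one$ is positive. The forgetful functor to $\cB$ preserves positive and non-negative objects.
\end{lem}
\begin{proof}
The first claim implies the second, because the forgetful functor preserves colimits and sends $\sK^{\otimes k}[-j]$ to $\cO\otimes\sK^{\otimes k}[-j]$. Suppose that the first claim holds for the $i$-th stage, with algebra $\cO_i$. If the next extension is by $W$, then $\cO_{i+1}/\cO_i$ is filtered by the objects $\Sym^kW$ with $k\ge1$. It is therefore positive, also as an object of $\cB$. We take $\cO=\colim\cO_i$.
\end{proof}

\subsection{Short filtrations}
Filtered objects are functors $\N\to\cC$, and graded objects are $\N$-graded unless stated otherwise. Both carry the Day convolution. We write $X(m)$ for $X$ with its weights raised by $m$. A filtered algebra $\tilde A$ with colimit $A$ is \emph{short} if $\one\to\tilde A_0$ is an equivalence and $\tilde A_i\to A$ is an equivalence for $i\ge2$.

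\begin{lem}\label{lem:short}\leavevmode
\begin{enumerate}
\item Short filtered algebras with colimit $A$ are equivalent to factorisations $\one\to\tilde A_1\to A$ of the unit. If $\tilde C$ and $\tilde A$ are short, the lifts of an algebra map $C\to A$ are the maps $\tilde C_1\to\tilde A_1$ under $\one$ and over $A$.
\item Graded algebras that are $\one$ in weight $0$ and zero in weights $\ge3$ are equivalent to triples $(V,V',\Sym^2V\to V')$.
\end{enumerate}
\end{lem}
\begin{proof}
Filtered algebras with a map to the constant one $A$ are algebras in $\Fun(\N,\cC_{/A})$. Restriction to $\{0\le1\}$ is a symmetric monoidal localisation onto the category of arrows with the pushout product. Its local objects are those that equal $A$ from stage $2$ on. On arrows with source $\one$, the pushout product is the coproduct of $(\cC_{/A})_{\one/}$. In a cocartesian symmetric monoidal category, algebras are the same as objects \cite[\S2.4.3]{HA}. This proves (1), as the localisation of $\tilde C$ is $\one\to\tilde C_1$.

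For (2), such an algebra is the unitalisation of a non-unital algebra in weights $1$ and $2$. Modulo weights $\ge3$, the free algebra monad sends $(V,V')$ to $(V,V'\oplus\Sym^2V)$. Its algebras are the stated triples.
\end{proof}

Let $x\colon C\to\one[-d]$ be a map in $\cC$ extending $x_0$. As $x$ is null on the unit, Lemma \ref{lem:short} gives a short filtered algebra
\[
\tilde C=\big(\one\to\fib(x)\to C\big),\qquad \gr\,\tilde C=\one\oplus C'(1)\oplus\one(2)[-d],
\]
where $C'=\fib(x)/\one$. The product of $\gr\,\tilde C$ is a form on $C'$.

\begin{defn}\label{defn:L}
Let $\fL(\cC)$ be the space of extensions $x$ of $x_0$, together with an object $V$ with a nondegenerate form and an isometric map $C'\to V$.
\end{defn}

\begin{prop}\label{prop:linear}
There is a map $\fL\to\fB$ that is a finite composite of elementary extensions by positive objects. In $\cU(\fL)$:
\begin{enumerate}
\item $V$ is a finite iterated extension of $\sK[-n]$ and of objects $\one[-j]$ with $j\ge2$;
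\item $C'$ is scalar of degree $\ge2$;
\item $V/C'$ has type $\{(1,n)\}\cup\{(0,j):j\ge n\}$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $P=\bigoplus_{2\le i\le n}H^i(B)[-i]$. Since $x$ is null on $P$, we have $C'=P\oplus D$ with $D=\fib(C^{>n}\to\one[-d])$. The object $D$ is scalar of degree $\ge n+1$, which gives (2). The product $\Sym^2P\to C$ factors through $C^{\le d}$. So the form on $P$ does not depend on $x$: it is the cup product evaluated on $\ell_*[M]$. Write $P=P'\oplus L$, where $L$ is the radical and $P'$ is a nondegenerate subspace of $H^n(B)$.

\emph{Step 1: isometric maps from $P$.} An isometric map $P'\to V$ splits off an orthogonal summand. Thus a nondegenerate $V$ with an isometric map from $P$ is the same as a nondegenerate $V'$ with an isotropic map $L\to V'$.

We now use algebraic surgery in the category of dualisable objects of $\cC$ \cite[\S2.4]{CDH}. It identifies, naturally in $\cC$, the space of isotropic maps $L\to V'$ with the space of Poincar\'e cobordisms $V'\ot Y\to U$ together with an identification $\fib(Y\to U)\simeq L$. By duality, such an identification is the same as one of $\fib(Y\to V')$ with $L^*:=L^\vee[-d-1]$. Reading the cobordism backwards, we find that our data are equivalent to a nondegenerate $U$ with an isotropic map $L^*\to U$.

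This defines the map to $\fB$. It also shows that $V/P$ is an extension of $L^\vee[-d]$ by $U=\sK[-n]$. This gives (1). It gives (3) as well, because $L^\vee[-d]$ and $D[1]$ are scalar of degree $\ge n$.

The complex $L^*$ lies in degrees $\ge n+1$. Choosing a map $L^*\to U$ is an elementary extension by $L^*\otimes U^\vee\simeq L^*\otimes\sK[n]$. Making it isotropic is an elementary extension by $\Sym^2(L^*)[d+1]$. Both objects are positive.

\emph{Step 2: the choice of $x$.} This is an elementary extension by the positive object $C^{>d}[d]$.

\emph{Step 3: the extension to $D$.} We have $\Sym^2C'=\Sym^2P\oplus(P\otimes D)\oplus\Sym^2D$. A map $D\to V$ with the required homotopy on $P\otimes D$ is a lift of a given map $D\to P^\vee[-d]$ along $V\to P^\vee[-d]$. The fibre of the latter map is $(V/P)^\vee[-d]$. So this is an elementary extension by $(D\otimes V/P)[d]$. The homotopy on $\Sym^2D$ is an elementary extension by $\Sym^2(D)[d+1]$. Both objects have type $\{k\le1,\ j\ge1\}$, and hence are positive.
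\end{proof}

\section{From linear data to Frobenius algebras}\label{sec:tower}
In this section we recover $\fF$ from $\fL$, by regarding a Frobenius algebra as a deformation of its associated graded algebra.

\subsection{The deformation tower}
Let $R_\infty=\Q[\tau]$, graded with $\tau$ of weight $1$, and let $R_m=\Q[\tau]/\tau^{m+1}$. Filtered objects are the same as graded $R_\infty$-modules, and $\gr$ is base change to $R_0=\Q$.

By Lemma \ref{lem:short}(2), a point of $\fL(\cC)$ is the same as a choice of $x$ and of a graded algebra
\[
A^0=\one\oplus V(1)\oplus\one(2)[-d]\quad\text{under}\quad C^0:=\gr\,\tilde C,
\]
such that $A^0/C^0$ is concentrated in weight $1$ and the product on $V$ is nondegenerate. Nondegeneracy says that $A^0$ is dualisable and that, as a $\Z$-graded $A^0$-module,
\begin{equation}\label{eq:selfdual}
A^0\simeq(A^0)^\vee(2)[-d].
\end{equation}

Let $R$ be a graded $R_\infty$-algebra which is $\Q$ in weight $0$. We define $\fD(R)(\cC)$ as the space of choices of $x$ and of a graded algebra under $\tilde C\otimes_{R_\infty}R$ whose base change to $R_0$ is a point of $\fL(\cC)$. Thus $\fD(R_0)=\fL$.

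\begin{lem}\label{lem:Dinfty}
There are natural equivalences $\fF\simeq\fD(R_\infty)\simeq\lim_m\fD(R_m)$.
\end{lem}
\begin{proof}
The second equivalence holds because base change to $R_m$ does not affect the weights $\le m$.

For the first, fix $x$, and let $\tilde A$ be a filtered algebra under $\tilde C$ such that $\gr(\tilde A/\tilde C)$ is concentrated in weight $1$. Then $\tilde A$ is short. By Lemma \ref{lem:short}(1), it amounts to an algebra map $f\colon C\to A$ and a factorisation $\tilde C_1\to\tilde A_1\to A$ for which $C/\tilde C_1\to A/\tilde A_1$ is an equivalence. Such a factorisation is a retraction of $C/\tilde C_1\to A/\tilde C_1$. As $C/\tilde C_1=\one[-d]$, this is a map $\lambda\colon A\to\one[-d]$ with a homotopy $\lambda f\simeq x$.

It remains to compare the nondegeneracy conditions. The object $A$ is dualisable if and only if $V=\gr_1\tilde A$ is. In that case $\lambda$ induces a map $\tilde A\to\tilde A^\vee(2)[-d]$, which is an equivalence on all graded pieces except possibly in weight $1$. So it is an equivalence on colimits if and only if the form on $V$ is nondegenerate.
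\end{proof}

\begin{nota}
Let $\LL=\LL_{A^0/C^0}$ be the relative cotangent complex of the universal example, and let $\LL_w\in\cU(\fL)$ be its part of weight $w$.
\end{nota}

\begin{prop}\label{prop:tower}
For $m\ge1$, the map $\fD(R_m)\to\fD(R_{m-1})$ is an elementary extension by the image of $W_m:=\LL_{m+2}[d-1]$.
\end{prop}
\begin{proof}
We first show that $\fD$ preserves pullbacks $R=R'\times_{R''}R_0$ of algebras as above. Consider the base change functor on graded modules in $\cC$,
\[
\Mod_R\to\Mod_{R'}\times_{\Mod_{R''}}\Mod_{R_0}.
\]
Its right adjoint takes the fibre product of a triple of modules, and the unit is an equivalence by exactness of the tensor product. Base change does not alter the lowest non-zero weight of a module. So the three members of a non-zero triple agree in their lowest weight, and their fibre product is non-zero. The right adjoint is thus conservative, and base change is an equivalence. Passing to algebras under $\tilde C\otimes_{R_\infty}-$ proves the claim.

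Let $I$ be a graded complex of positive weight. Let $\Def(A^0;I)$ be the fibre of $\fD(R_0\oplus I)\to\fD(R_0)$ at $A^0$, pointed by the trivial deformation. We have $R_0\oplus I=R_0\times_{R_0\oplus I[1]}R_0$, and therefore $\Def(A^0;I)\simeq\Omega\Def(A^0;I[1])$. This loop space is the space of automorphisms of the trivial deformation $A^0\oplus A^0\otimes I[1]$ over $A^0$. Every endomorphism over $A^0$ is invertible, so we obtain
\[
\Def(A^0;I)\simeq\map_{A^0}(\LL,A^0\otimes I[1]).
\]

Now take $I=\Q(m)[1]$. The square-zero extension $R_m\to R_{m-1}$ is a pullback $R_m=R_{m-1}\times_{R_0\oplus I}R_0$. Hence a point of $\fD(R_{m-1})$ determines a point of $\Def(A^0;I)$, and its lifts to $\fD(R_m)$ are the paths from there to the base point. By \eqref{eq:selfdual},
\[
\Def(A^0;I)\simeq\map_{A^0}\big(\LL,(A^0)^\vee(m+2)[2-d]\big)\simeq\map_\cC(\LL_{m+2}[d-2],\one).
\]
All these identifications commute with tensor functors. The universal point of $\fD(R_{m-1})$ therefore provides the map $o\colon W_m[-1]\to\one$ of Definition \ref{defn:elementary}.
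\end{proof}

\subsection{The degree estimate}
\begin{prop}\label{prop:estimate}
The object $W_m$ has type $\{k\le m+2,\ j\ge m\}$. In particular it is positive.
\end{prop}
\begin{proof}
Let $J=A^0/C^0$, a $C^0$-module with underlying object $(V/C')(1)$. The complex $\LL$ is given by the derived indecomposables of the augmented $A^0$-algebra $A^0\otimes_{C^0}A^0$. The augmentation ideal of this algebra is $A^0\otimes_{C^0}J$.

Place the augmentation ideal in filtration $1$. The associated graded algebra has trivial product, so its indecomposables are given by the Harrison complex with zero differential. Hence $\LL$ has an exhaustive filtration whose $s$-th graded piece, for $s\ge1$, is a retract of a finite sum of copies of
\[
\big(A^0\otimes_{C^0}J^{\otimes_{C^0}s}\big)[s-1].
\]
The object in brackets is an extension of $J^{\otimes_{C^0}(s+1)}$ by $J^{\otimes_{C^0}s}$. So $\LL$ is built from the objects $J^{\otimes_{C^0}a}[e]$ with $a\ge1$ and $e\in\{a-1,a-2\}$. For $a=1$ this object is concentrated in weight $1$, so only the terms with $a\ge2$ contribute to $\LL_{m+2}$.

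The bar construction filters $J^{\otimes_{C^0}a}$ by finite sums of objects
\[
J^{\otimes a}\otimes\big((C^0/\one)[1]\big)^{\otimes b}.
\]
The object $(C^0/\one)[1]$ is $C'[1]$ in weight $1$ and $\one[1-d]$ in weight $2$. By Proposition \ref{prop:linear}(2), its part of weight $w$ is scalar of degree $\ge w$. By Proposition \ref{prop:linear}(3), the object $J^{\otimes a}$ has weight $a$ and type $\{k\le a,\ j\ge an\}$. In total weight $m+2$ we thus have $2\le a\le m+2$. After shifting by $[e]$ and by $[d-1]$, we only meet objects $\sK^{\otimes k}[-j]$ with $k\le a$ and
\[
j\ \ge\ an+(m+2-a)-(a-1)-(2n-1)\ =\ m+(a-2)(n-2)\ \ge\ m.
\]
Finally, $m+2\le3m$.
\end{proof}

Combining Lemmas \ref{lem:positive} and \ref{lem:Dinfty} with Propositions \ref{prop:linear}, \ref{prop:tower} and \ref{prop:estimate}, we obtain the following.

\begin{thm}\label{thm:affine}
We have $\cU(\fF)\simeq\Mod_\cO(\cB)$ for an algebra $\cO\in\cB$ such that $\cO/\one$ is positive. The universal Frobenius algebra $A$ is a finite iterated extension of the free modules on $\sK[-n]$ and on objects $\one[-j]$ with $j\ge0$. In particular the underlying object $Y_S\in\cB$ of $A^{\otimes S}$ is non-negative.
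\end{thm}

\section{Comparison with the moduli space}\label{sec:comparison}
In this section we specialise $\cO$ to the form $K$ and relate it to $\fM=\fM(M,\ell)$. No assumption on the genus is needed here.

\subsection{The rational moduli space}
Cochains give a map $\fM\to\fF(\Mod_\Q)$; let $\fM_\Q$ be the component that it hits. The spaces of maps from $C^*(M)$ and from $C^{\le d}$ to $\Q[-d]$ are discrete. So by \ref{R1}, $\fM_\Q$ classifies the self-equivalences of $M_\Q$ over $B_\Q$ that fix the fundamental class.

We compute the image of $(M,\ell)$ in $\fB(\Mod_\Q)$. The complex $V$ has cohomology $H^i(M)$ in the degrees $0<i<d$. Since $\ell$ is admissible, $P$ injects into it, bijectively in degrees $<n$. So $U$ has no cohomology below degree $n$, and by duality none above. Its cohomology in degree $n$ is $H^n(B)^\perp\subseteq H^n(M)$ modulo the radical, which Poincar\'e duality identifies with $K$. Hence the component of $\fB(\Mod_\Q)$ hit by $\fM$ is $\bB\bG(\Q)$, where $\bG$ is the isometry group of $K$.

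\begin{nota}
Let $\cD(\bG)$ be the derived category of algebraic representations of $\bG$, which is semisimple. Let $\rho\colon\cB\to\cD(\bG)$ be the tensor functor sending $\sK$ to $K$. We write $\cO_K$ for the algebra in $\Mod_\Q$ underlying $\rho\cO$, and $F_\Q=\map(\cO_K,\Q)$.
\end{nota}

\begin{lem}\label{lem:FQ}
The space $F_\Q$ is connected, nilpotent and rational, with cochain algebra $\cO_K$. It is the homotopy fibre of $\fM_\Q\to\bB\bG(\Q)$.
\end{lem}
\begin{proof}
Since $\cO/\one$ is positive, $\cO_K$ is connected. Its cotangent complex at the point given by $(M,\ell)$ is filtered by the values at this point of the objects by which we extended in Propositions \ref{prop:linear} and \ref{prop:tower}. Each value has finite-dimensional cohomology in every degree. For $W_m$ this holds because only finitely many of the pieces in the proof of Proposition \ref{prop:estimate} have weight $m+2$. As $W_m$ lies in degrees $\ge m$, the minimal model of $\cO_K$ has finitely many generators in each degree, and \ref{R1} applies.

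By Theorem \ref{thm:affine}, $F_\Q$ is the fibre of $\fF(\Mod_\Q)\to\fB(\Mod_\Q)$ at $K[-n]$. Being connected, it maps into $\fM_\Q$.
\end{proof}

\subsection{The arithmetic group}
\begin{prop}\label{prop:arithmetic}
The image $\Gamma$ of $\pi_1\fM$ in $\bG(\Q)$ is arithmetic. If $F$ is the homotopy fibre of $\fM\to\bB\Gamma$, then $F\to F_\Q$ is an isomorphism on rational cohomology.
\end{prop}
\begin{proof}
The space $\fM$ is a component of $\map(M,B)\hq\hAut^+(M)$, and similarly for $\fM_\Q$. By \ref{R2}, applied to $B$ and to $M$, the map $\fM\to\fM_\Q$ rationalises $\pi_i$ for $i\ge2$. On fundamental groups it gives a map of extensions
\[
(1\to\Pi\to\Lambda\to\Sigma\to1)\ \longrightarrow\ (1\to\Pi_\Q\to\Lambda_\Q\to\Sigma_\Q\to1).
\]
Here $\Pi$ is a quotient of $\pi_1(\map(M,B),\ell)$; it is finitely generated nilpotent, with rationalisation $\Pi_\Q$. The groups $\Sigma\subseteq\pi_0\hAut(M)$ and $\Sigma_\Q\subseteq\bH(\Q)$ are the stabilisers of the fundamental class and of the homotopy class of $\ell$. By \ref{R3}, the map $\Lambda\to\Lambda_\Q$ has finite kernel.

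Let $H_\Z\subset\bH(\Q)$ be the arithmetic image of $\pi_0\hAut(M)$. The preimage of $\Sigma_\Q$ in $\pi_0\hAut(M)$ permutes the homotopy classes of maps $M\to B$ that rationalise to $\ell_\Q$, and there are finitely many of these. Hence:
\begin{equation}\label{eq:finiteindex}
\text{the image of $\Sigma$ has finite index in $H_\Z\cap\Sigma_\Q$.}
\end{equation}

We show that $\Gamma$ is arithmetic. It preserves a lattice in $K$, so it is enough to find an arithmetic subgroup inside it. As $\bG$ is reductive, $\rho\cO$ has an equivariant minimal model, and thus an equivariant augmentation. This is a point of $\fF(\cD(\bG))$ over $K[-n]$. Its underlying point lies in the connected space $F_\Q$, so it is equivalent to the one given by $(M,\ell)$.

Taking an equivariant minimal model of the corresponding Frobenius algebra, we obtain a homomorphism of algebraic groups $s\colon\bG\to\bH$. For $\gamma\in\bG(\Q)$, the element $s(\gamma)$ lies in $\Sigma_\Q$ and acts on $K$ by $\gamma$. The group $s^{-1}(H_\Z)$ contains an arithmetic subgroup of $\bG(\Q)$. By \eqref{eq:finiteindex}, a finite index subgroup of the latter lies in $\Gamma$.

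Next, let $\Lambda^0=\pi_1F$ and $\Lambda^0_\Q=\pi_1F_\Q$ be the kernels of the maps from $\Lambda$ and $\Lambda_\Q$ to $\bG(\Q)$. They contain $\Pi$ and $\Pi_\Q$. We claim that every $\gamma\in\Lambda^0_\Q$ has a positive power in the image of $\Lambda^0$. The elements with this property form a subgroup, because $\Lambda^0_\Q$ is nilpotent, and this subgroup contains $\Pi_\Q$.

The element $\gamma$ acts trivially on $H^{<n}(M)$ and on $H^n(B)\subseteq H^n(M)$. By duality it acts trivially on $H^{>n}(M)$ and on $H^n(M)/H^n(B)^\perp$. It also acts trivially on $K$, so it acts unipotently on $H^*(M)$. By \ref{R3} its image in $\bH(\Q)$ is unipotent, and hence has a positive power in $H_\Z$. By \eqref{eq:finiteindex}, some positive power of $\gamma$ is the product of the image of an element $\gamma'\in\Lambda$ and of an element of $\Pi_\Q$. Necessarily $\gamma'\in\Lambda^0$, and the claim follows.

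Thus the quotient of $\Lambda^0$ by a finite normal subgroup is a nilpotent group with rationalisation $\Lambda^0_\Q$. The two groups therefore have the same rational homology, also with coefficients in a nilpotent rational $\Lambda^0_\Q$-module. The map $F\to F_\Q$ is a rational equivalence on universal covers, and $F_\Q$ is nilpotent. We conclude by comparing the spectral sequences of the universal covers.
\end{proof}

The tensor functor $\cB\to\Fun(\fM,\Mod_\Q)$ factors through $\rho$ and through $\Fun(\bB\Gamma,\Mod_\Q)$. For every $\cO$-module $Y$ we thus have a natural map from $\rho Y$ to the pushforward, along $\fM\to\bB\Gamma$, of the local system on $\fM$ given by $Y$. For $Y=\cO$ it is an equivalence, by Lemma \ref{lem:FQ} and Proposition \ref{prop:arithmetic}. It is then also an equivalence for $Y=\cO\otimes\sK^{\otimes k}$ and for finite extensions of shifts of these modules. By Theorem \ref{thm:affine} this includes $A^{\otimes S}$, so that
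\begin{equation}\label{eq:descent}
C^*(\fM^S)\simeq(\rho Y_S)^{h\Gamma}.
\end{equation}
Under this equivalence, the map $\langle Y_S\rangle\to C^*(\fM^S)$ induced by the universal fibration is the composite $\langle Y_S\rangle\to(\rho Y_S)^\bG\to(\rho Y_S)^{h\Gamma}$.

\section{The stable range}
In this section we prove the results of the introduction. We regard $\Q$ as an $\cE$-algebra through $\rho$. For $X\in\cB$ we then have a natural map
\[
c_X\colon\langle X\rangle\otimes_\cE\Q\to(\rho X)^\bG.
\]

\subsection{Invariants}
\begin{lem}\label{lem:invariants}
Let $X\in\cB$ be non-negative.
\begin{enumerate}
\item The complex $\langle X\rangle\otimes_\cE\Q$ lies in degrees $\ge0$, and in degrees $\ge1$ if $X$ is positive.
\item The representation $H^j(\rho X)$ is a sum of constituents of the $K^{\otimes k}$ with $k\le3j$.
\item If $\dim K\ge3(N+1)$, then $\fib(c_X)$ lies in degrees $\ge N+2$.
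\end{enumerate}
\end{lem}
\begin{proof}
All functors involved preserve colimits, and each assertion is stable under extensions, retracts and filtered colimits. So let $X=\sK^{\otimes k}[-j]$ with $k\le3j$. By the discussion after Notation \ref{nota:B}, the complex $\langle X\rangle\otimes_\cE\Q$ is the vector space on the perfect matchings of $k$ points, placed in degree $j$. This gives (1), and (2) is clear. The map $c_X$ is the usual surjection onto the invariant tensors, so its fibre lies in degree $j$. If $j\le N+1$, then $k\le\dim K$ and $c_X$ is bijective.
\end{proof}

\begin{prop}\label{prop:Z}
Let $Z=\langle\cO\rangle\otimes_\cE\Q$. The graph classes induce equivalences
\[
\Sym(H^{>0}(\cW))\simeq Z,\qquad Z\otimes\cW_S[-d|S|]\simeq\langle Y_S\rangle\otimes_\cE\Q.
\]
\end{prop}
\begin{proof}
The second equivalence follows from \eqref{eq:HomF} and $A\simeq A^\vee[-d]$.

For the first, note that $Z$ is connected by Lemma \ref{lem:invariants}(1). Thus it has an augmentation, and $\LL_Z\otimes_Z\Q$ lies in degrees $\ge1$. By \eqref{eq:HomF} we have
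\[
Z\simeq\big(\Sym(\cW)\otimes_{\Sym(C^{\le d}[d])}\Q\big)\otimes_\cE\Q.
\]
The fibre of $\cW\to\LL_Z\otimes_Z\Q$ is therefore an extension of $\LL_\cE\otimes_\cE\Q$ by $C^{\le d}[d]$. Both lie in degrees $\le0$, the former because $\cE$ does. It follows that $H^{>0}(\cW)\cong H^*(\LL_Z\otimes_Z\Q)$.

After choosing cocycle representatives, we get a map $\Sym(H^{>0}(\cW))\to Z$ of connected algebras that is an equivalence on cotangent complexes. It is an equivalence by \ref{R1}.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $g_N=\max(b_N,\lceil3(N+1)/2\rceil)$, so that $\dim K\ge3(N+1)$. Since $\cD(\bG)$ is semisimple, \eqref{eq:descent} gives
\[
H^p(\fM^S)\cong\bigoplus_{i+j=p}H^i(\Gamma;H^j(\rho Y_S)).
\]
The group $\Gamma$ is arithmetic by Proposition \ref{prop:arithmetic}. By Lemma \ref{lem:invariants}(2) and Theorem \ref{thm:Borel}, only the trivial constituents of $H^j(\rho Y_S)$ contribute for $p\le N$. Hence the product map
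\[
\Bor_n\otimes H^*\big((\rho Y_S)^\bG\big)\to H^*(\fM^S)
\]
is an isomorphism in degrees $\le N$. By Lemma \ref{lem:invariants}(3) we may replace $(\rho Y_S)^\bG$ with $\langle Y_S\rangle\otimes_\cE\Q$. By Proposition \ref{prop:Z}, the map
\[
\Bor_n\otimes\Sym(H^{>0}(\cW))\otimes H^*(\cW_S[-d|S|])\to H^*(\fM^S)
\]
given by $\kappa$ and $\kappa_S$ is thus an isomorphism in degrees $\le N$. For $S=\emptyset$ this is (1). The last tensor factor lies in degrees $\ge0$ by Lemma \ref{lem:invariants}(1), so (2) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:A1}]
Take $B=*$. The summands $\Q[d]$ and $C_*(\bB O(2))$ of $\cW$ lie in degrees $\le0$. For $r\ge2$ we have $H_k(\Out(F_r))=0$ if $k>2r-3$ \cite{CV}, and $d(r-1)>2r-3$. So all remaining summands lie in positive degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Postnikov truncation gives a map $\bB\hAut^+(M)\to\bB\cA$ with homotopy fibre $\fM=\fM(M,\ell)$. In Subsection \ref{subsec:integration} we allowed $C$ to be any algebra in $\cC$. We apply this in $\Fun(\bB\hAut^+(M),\Mod_\Q)$ to the cochains of the fibrewise truncation. The first map in \eqref{eq:integration} then yields a map $\bB\hAut^+(M)\to X\hq\cA$ over $\bB\cA$, which on fibres is the adjoint of $\kappa$.

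The image $\Gamma'$ of $\pi_0\hAut^+(M)$ in $\bG(\Q)$ preserves a lattice and contains $\Gamma$, so it is arithmetic. Consider the resulting map over $\bB\cA$
\[
\bB\hAut^+(M)\to(X\hq\cA)\times\bB\Gamma',
\]
which on fibres is $\fM\to X\times\bB\Gamma'$. The space $X$ is a product of Eilenberg--MacLane spaces with $\pi_iX=H^i(\cW)^\vee$. These groups are finite-dimensional for $i\le N+1$, by Proposition \ref{prop:Z}, Lemma \ref{lem:invariants}(3) and the finite type of $\cO_K$. So $H^*(X)=\Sym(H^{>0}(\cW))$ in degrees $\le N+1$.

By Theorems \ref{thm:A} and \ref{thm:Borel}, the map on fibres is a cohomology isomorphism in degrees $\le N+1$. The claim follows by comparing Serre spectral sequences.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B1}]
By the Lefschetz theorem, the hyperplane class $h$ defines an $n$-connected map $\ell\colon M\to B=K(\Z,2)$. Its genus is $b_n(M)/2$. We have $C=\Q[h]$ and $G\otimes C=\Sym(C_*(G)[-2])$, and we compute $\cW$ rank by rank.

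In rank $0$ we get the fibre integrals $\kappa(h^j)$, in degree $2j-2n$. In rank $1$, the part of polynomial degree $0$ lies in degrees $\le0$. The part of polynomial degree $j\ge1$ is spanned by $h^j$ and $h^{j-1}dh$, and Connes' operator sends the first to a non-zero multiple of the second. The reflection fixes $h^j$, so the $O(2)$-homotopy orbits consist of one class in degree $2j$.

In rank $r\ge2$ we have $\chi(G)\neq0$, so the Becker--Gottlieb transfer splits $C_*(G)\simeq\Q\oplus H_1(F_r)[1]$ equivariantly. Hence $G\otimes C\simeq\Q[h]\otimes\Lambda^*H_1(F_r)$, with $H_1(F_r)$ in degree $1$. This gives the last family of generators.

Since $n$ is odd, orientation-preserving self-equivalences of $M$ fix $h$. So $\fM(M,\ell)\to\bB\hAut^+(M)$ has fibre $K(\Z,2)$. The class $\kappa(h^{n+1})$ restricts on this fibre to $(n+1)\deg(M)$ times a generator. By the Leray--Hirsch theorem, $H^*(\bB\hAut^+(M))$ is the quotient of $H^*(\fM(M,\ell))$ by $\kappa(h^{n+1})$. We conclude by Theorem \ref{thm:A}.
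\end{proof}

\end{document}
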